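\documentclass{amsart}
\usepackage{amssymb,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\e}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}

\title{Exceptional sets for restricted projections in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\gamma$ be a non-degenerate $C^2$ curve in $\mathbb S^2$ and let $\pi_\theta$ be the orthogonal projection onto $\gamma(\theta)^\perp$. For a Borel set $A\subset\R^3$ of dimension $\alpha$ and $s\le\min\{\alpha,2\}$, we show that $\{\theta:\dim\pi_\theta(A)<s\}$ has dimension at most $\max\{3s/2-\alpha,0\}$. We also prove the bound $\max\{2s-\alpha-1,3/4\}$, which is sharp when $2s-\alpha\ge7/4$. If the Hausdorff and packing dimensions of $A$ agree, we obtain the sharp bound $\max\{s-2\alpha/3,\,2s-\alpha-1,\,0\}$ for all $s$. The analogous results for projections to lines include a conjecture of Green, Harris, Ou, Ren and Tammen.
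\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a $C^2$ curve $\gamma:[0,1]\to\mathbb S^2$ which is \emph{non-degenerate}, meaning that $\gamma,\gamma',\gamma''$ are everywhere linearly independent. Write $\pi_\theta$ for the orthogonal projection onto $\gamma(\theta)^\perp$, and put $\rho_\theta(x)=x\cdot\gamma(\theta)$. We study the Hausdorff dimension of the sets
\[
E_s(A)=\{\theta:\dim\pi_\theta(A)<s\},\qquad E'_s(A)=\{\theta:\dim\rho_\theta(A)<s\}.
\]
Gan, Guo, Guth, Harris, Maldague and Wang \cite{G6} proved that $\dim E_s(A)\le(1+s-\dim A)_+$ for $s<2$. Our first theorem lowers this bound whenever it is positive and $s\le\dim A$. For $s>\dim A$ every parameter is exceptional.

\begin{theorem}\label{planes}
Let $A\subset\R^3$ be a Borel set with $\dim A=\alpha$, and let $0\le s\le\min\{\alpha,2\}$. Then
\begin{align}
\dim E_s(A)&\le\big(\tfrac{3s}2-\alpha\big)_+,\label{b1}\\
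\dim E_s(A)&\le\max\big\{2s-\alpha-1,\ \tfrac34\big\}.\label{b2}
\end{align}
\end{theorem}

At $s=\alpha\le2$ the bound of \cite{G6} equals $1$. We get the following instead.

\begin{corollary}
If $\alpha\le2$, then $\dim\pi_\theta(A)=\alpha$ outside a set of $\theta$ of dimension at most $\alpha/2$. If $7/4\le\alpha\le2$, this set has dimension at most $\alpha-1$.
\end{corollary}

Under a regularity assumption on $A$ we obtain more.

\begin{theorem}\label{regular}
In Theorem \ref{planes}, suppose also that $A$ has packing dimension $\alpha$. Then
\begin{equation}\label{b3}
\dim E_s(A)\le\max\big\{s-\tfrac{2\alpha}3,\ 2s-\alpha-1,\ 0\big\}.
\end{equation}
\end{theorem}

The same proof treats projections to lines.

\begin{theorem}\label{lines}
Let $A\subset\R^3$ be a Borel set with $\dim A=\alpha$, and let $0\le s\le\min\{\alpha,1\}$. Then
\[
\dim E'_s(A)\le\big(\tfrac{3s-\alpha}2\big)_+\qquad\text{and}\qquad \dim E'_s(A)\le\max\big\{2s-\alpha,\ \tfrac34\big\}.
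\]
If $A$ has packing dimension $\alpha$, then
\begin{equation}\label{b4}
\dim E'_s(A)\le\max\big\{s-\tfrac\alpha3,\ 2s-\alpha,\ 0\big\}.
\end{equation}
\end{theorem}

\begin{proposition}\label{examples}
Let $\gamma(\theta)$ be the unit vector in the direction $(1,\theta,\theta^2)$. For no admissible pair $(\alpha,s)$ can the right side of \eqref{b3} or \eqref{b4} be lowered.
\end{proposition}

Thus we find the sharp estimate for general Borel sets when $2s-\alpha\ge7/4$ for planes, and when $2s-\alpha\ge3/4$ for lines. We expect that \eqref{b3} and \eqref{b4} hold for all Borel sets in the remaining range too, but we have not been able to prove this. There, our bounds exceed the expected ones by a factor of at most $3/2$.

\subsection{Background of the problems}
F\"assler and Orponen \cite{FO} conjectured that Marstrand's theorem holds for the families $\rho_\theta$ and $\pi_\theta$. This was proved in \cite{KOV,PYZ} for lines and in \cite{G6} for planes. To our knowledge, the best general exceptional set estimates were the one in \cite{G6} for planes, and the following two for lines: $\dim E_s'\le s$, due to Pramanik, Yang and Zahl \cite{PYZ}, and $\dim E_s'\le(1+\frac{s-\alpha}2)_+$, due to Gan, Guth and Maldague \cite{GGM}. Xie \cite{Xie} recently proved a Furstenberg-type version of the latter at $s=1$. The projection theorem of He \cite{He} addresses the lower end of the range, where $s$ is near $2\alpha/3$ for planes and near $\alpha/3$ for lines.

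Green, Harris, Ou, Ren and Tammen \cite[\S1.2]{GHORT} conjectured the first bound in Theorem \ref{lines}, which interpolates between these results. Theorem \ref{lines} confirms their conjecture. It also shows that the conjectured bound is not always optimal.

In the plane, the sharp exceptional set estimate is due to Orponen and Shmerkin \cite{OS} for regular sets and to Ren and Wang \cite{RW} in general. Its discretized form is the only deep result that we use. Recent papers \cite{OS2,CSWZ} prove Marstrand-type theorems for fractal families of projections that are non-concentrated at most scales. An exceptional set need not have this property.

\subsection{An overview of the method}
Each $\theta$ determines a moving frame, and hence a family of planks with sides $\de^u\times\de^v\times\de^w$. Take measures on $A$ and on the exceptional set. Let $\de^{h(u,v,w)}$ be the mass of a typical plank, and $\de^{G(\tau)}$ the mass of a typical parameter interval of length $\de^\tau$. As $\de\to0$ we obtain Lipschitz functions $h$ and $G$. The projections to lines and planes have dimensions governed by $h(1,0,0)$ and $h(1,1,0)$.

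Near a point with $u-v>v-w$, varying $\theta$ at scale $\de^{u-v}$ produces a planar projection problem in the first two coordinates. The planar theorem then compares the partial derivatives $h_1$ and $h_2$. If $v-w>u-v$, it compares $h_2$ and $h_3$. As a warm-up, suppose that $h$ is linear with slopes in $(0,1)$ and that $G(\tau)=t\tau$. The comparisons read $h_1\ge h_2+t$ and $h_2\ge h_3+t$. Since $h_1+h_2+h_3=\alpha$, we get $h_1+h_2\ge2\alpha/3+t$, which is the first term in \eqref{b3}.

For nonlinear $h$, the main observation is that submodularity forces $h$ to be differentiable at almost every point of the plane $u-v=v-w$. Both comparisons hold there. The rest is a one-dimensional argument.

Several ideas are borrowed. Limits of multi-parameter branching functions appear in Cohen, Pohoata and Zakharov \cite{CPZ}. Submodularity for anisotropic boxes is central in B\'enard and He \cite{BH}. Our division into a pointwise estimate and a block estimate parallels the regular and semi-well-spaced cases of \cite{RW}. The block estimate is modelled on Mann's inequality for sumsets \cite{Mann}. The examples are digit versions of the lattice examples of Kaufman and Mattila \cite{KM}.

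\medskip\noindent\textbf{Notation.}
We write $a_+=\max\{a,0\}$. The symbols $\vee,\wedge$ denote the coordinatewise maximum and minimum, and $h_i$ is the $i$-th partial derivative of $h$. The $\Delta$-covering number of $X$ is $|X|_\Delta$. If $\cP$ is a partition, $\cP(x)$ is the cell containing $x$.

\section{Proof of Theorem \ref{planes}}

We reduce all three theorems to a statement about Lipschitz functions.

\begin{definition}
A \emph{profile} is a pair of functions $h:[0,1]^3\to\R$ and $G:[0,1]\to\R$ with the following properties. We write $g=G'$.
\begin{itemize}
\item[(P1)] $h$ and $G$ are nondecreasing and $1$-Lipschitz in each variable, and $G(0)=0$.
\item[(P2)] $h(\la\vee\la')+h(\la\wedge\la')\le h(\la)+h(\la')$ for all $\la,\la'$.
\item[(P3)] Let $h$ be differentiable at $\la$, where $1>\la_1>\la_2>\la_3>0$. Put $\tau=\max\{\la_1-\la_2,\la_2-\la_3\}$, and suppose that $g(\tau)$ exists and is positive. If $\la_i-\la_{i+1}=\tau$, then at $\la$
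\[
h_i=1\quad\text{or}\quad h_{i+1}=0\quad\text{or}\quad h_i\ge h_{i+1}+g(\tau).
\]
\end{itemize}
\end{definition}

Property (P2) says that an increment of $h$ in some of the variables is a nonincreasing function of the others.

\begin{theorem}\label{profile}
Let $\alpha\in[0,3]$ and $t\in(0,1]$. Let $(h,G)$ be a profile with $h(z,z,z)\ge\alpha z$ and $G(z)\ge tz$ for all $z\in[0,1]$.
\begin{itemize}
\item[(i)] We have
\[
h(1,0,0)\ge\min\{1,\alpha,\tfrac{\alpha+2t}3\},\qquad h(1,1,0)\ge\min\{2,\alpha,\tfrac{2(\alpha+t)}3\}.
\]
\item[(ii)] If $t>3/4$, then
\[
h(1,0,0)\ge\min\{1,\alpha,\tfrac{\alpha+t}2\},\qquad h(1,1,0)\ge\min\{2,\alpha,\tfrac{\alpha+1+t}2\}.
\]
\item[(iii)] If $h(z,z,z)=\alpha z$ for all $z$, then
\[
h(1,0,0)\ge\min\{1,\alpha,\tfrac{\alpha+t}2,\tfrac\alpha3+t\},\quad h(1,1,0)\ge\min\{2,\alpha,\tfrac{\alpha+1+t}2,\tfrac{2\alpha}3+t\}.
\]
\end{itemize}
\end{theorem}

\subsection{Discretization and passage to the limit}
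Call a $C^1$ orthonormal frame $(f_1,f_2,f_3)$ on $[0,1]$ \emph{admissible} if $f_1'\cdot f_3\equiv0$, while $f_1'\cdot f_2$ and $f_2'\cdot f_3$ never vanish. The frame $(\gamma,\gamma'/|\gamma'|,\gamma\times\gamma'/|\gamma'|)$ is admissible by non-degeneracy, and so is its reverse.

Fix an admissible frame and $\de=2^{-N}$. For $\la\in[0,1]^3$, let $\cP_{\la,\theta}$ be the partition of $\R^3$ that records, for each $i$, the dyadic interval of length $2^{-\lfloor N\la_i\rfloor}$ containing $x\cdot f_i(\theta)$. Let $I_\tau(\theta)$ be the dyadic interval of length $2^{-\lfloor N\tau\rfloor}$ containing $\theta$. The next proposition is proved in Appendix \ref{app}.

\begin{proposition}\label{limit}
Let $\de_n=2^{-N_n}\to0$. Let $\mu_n$ be probability measures on the unit ball, let $\nu_n$ be finitely supported probability measures on $[0,1]$, and let $\Omega_n$ be Borel sets with $(\mu_n\times\nu_n)(\Omega_n)\ge N_n^{-2}$. Then there is a profile $(h,G)$ and, along a subsequence, there are sets $\Omega_n'\subset\Omega_n$ of measure $\de_n^{o(1)}$ such that
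\begin{equation}\label{unif}
\mu_n(\cP_{\la,\theta}(x))=\de_n^{h(\la)+o(1)},\qquad \nu_n(I_\tau(\theta))=\de_n^{G(\tau)+o(1)},
\end{equation}
uniformly in $(x,\theta)\in\Omega_n'$, $\la\in[0,1]^3$ and $\tau\in[0,1]$.
\end{proposition}

We also use the discrete Frostman lemma \cite[Lemma 3.13]{FO}: a set $B\subset[0,1]$ contains a $\de$-separated set with $\gtrsim\mathcal H^t_\infty(B)\de^{-t}$ points, of which $\lesssim(r/\de)^t$ lie in any interval of length $r\ge\de$.

\begin{proof}[Proof that Theorem \ref{profile} implies Theorems \ref{planes}, \ref{regular} and \ref{lines}]
For lines, take $d=1$, $E=E_s'(A)$ and the frame above. For planes, take $d=2$, $E=E_s(A)$ and the reversed frame. In both cases the projection is given by the coordinates $(x\cdot f_i(\theta))_{i\le d}$. By countable stability of dimension we may assume $0<s<\min\{\alpha,d\}$. Let $0<t<\dim E$.

For large $n$, Frostman's lemma gives a probability measure $\mu_n$, with compact support in $A$, such that $\mu_n(B(x,r))\le C_nr^{\alpha-1/n}$. If $A$ has packing dimension $\alpha$, we restrict and renormalize $\mu_n$ so that its support has upper box dimension less than $\alpha+1/n$. After a dilation, the support lies in the unit ball.

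Take $N_0$ large in terms of $n$ and $\mu_n$. For $\theta\in E$, cover the projection of this support by dyadic cubes of side at most $2^{-N_0}$, with $\sum(\text{side})^s\le1$. For some $N=N(\theta)\ge N_0$, the preimage $A_\theta$ of the cubes of side $2^{-N}$ has $\mu_n(A_\theta)\ge N^{-2}$. There are at most $2^{Ns}$ such cubes. For some $N_n\ge N_0$, the set $\{\theta\in E:N(\theta)=N_n\}$ has $t$-dimensional Hausdorff content at least $N_n^{-2}\mathcal H^t_\infty(E)$. It therefore carries a finitely supported probability measure $\nu_n$ with $\nu_n(I)\lesssim N_n^2|I|^t$ whenever $|I|\ge\de_n=2^{-N_n}$.

Apply Proposition \ref{limit} to $\Omega_n=\{(x,\theta):\theta\in\operatorname{supp}\nu_n,\ x\in A_\theta\}$. The Frostman conditions give $h(z,z,z)\ge\alpha z$ and $G(z)\ge tz$.

For some $\theta$, the section of $\Omega_n'$ at $\theta$ has measure $\de_n^{o(1)}$. By \eqref{unif}, its intersection with $\operatorname{supp}\mu_n$ meets at least $\de_n^{-h(\la)+o(1)}$ cells of $\cP_{\la,\theta}$. Hence $h(1,0,0)\le s$ if $d=1$, and $h(1,1,0)\le s$ if $d=2$. Under the packing dimension hypothesis, the same count gives $h(z,z,z)\le\alpha z$.

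Since $s<\min\{\alpha,d\}$, each part of Theorem \ref{profile} now bounds $t$. For planes, (i) gives $t\le3s/2-\alpha$. Part (ii) gives $t\le3/4$ or $t\le2s-\alpha-1$. Part (iii) gives $t\le\max\{s-2\alpha/3,2s-\alpha-1\}$. The bounds for lines follow in the same way. Finally, let $t\nearrow\dim E$.
\end{proof}

\subsection{Proof of Theorem \ref{profile}(i) and (ii)}
Put
\[
h^*(u,v,w)=u+v+w-\alpha+h(1-w,1-v,1-u).
\]
At corresponding points $h_i^*=1-h_{4-i}$, and the two gaps $u-v$ and $v-w$ are interchanged. So $(h^*,G)$ is a profile. It satisfies the hypotheses of Theorem \ref{profile} with $3-\alpha$ in place of $\alpha$, and $h(1,1,0)=\alpha-1+h^*(1,0,0)$. In each of (i), (ii) and (iii), the second inequality for $h$ is therefore the first inequality for $h^*$. We only need to bound $h(1,0,0)$.

Let $\Pi=\{(u,v,w)\in(0,1)^3:u-v=v-w\}$.

\begin{lemma}\label{wall}
The function $h$ is differentiable, as a function of three variables, at $\mathcal H^2$-almost every point of $\Pi$.
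\end{lemma}

\begin{proof}
For almost every $u$, the derivative $a(v',w')=\partial_uh(u,v',w')$ exists for all rational $(v',w')$. By (P2), it is nonincreasing in both variables. Fix such a $u$. For $(u,v,2v-u)\in\Pi$ put
\begin{align*}
a^+(v)&=\inf\{a(v',w'):v'<v,\ w'<2v-u\},\\
a^-(v)&=\sup\{a(v',w'):v'>v,\ w'>2v-u\}.
\end{align*}
If $v<\tilde v$, then $a^+(v)\ge a^-(v)\ge a^+(\tilde v)$. So $a^+(v)=a^-(v)$ for all but countably many $v$. For such $v$, (P2) squeezes increments in the first variable between increments at rational points. This gives
\begin{equation}\label{squeeze}
h(u+\eta,v',w')-h(u,v',w')=a^+(v)\eta+o(|\eta|)
\end{equation}
as $(\eta,v',w')\to(0,v,2v-u)$. Thus \eqref{squeeze} holds at almost every point of $\Pi$.

By Rademacher's theorem, $h|_\Pi$ is also differentiable almost everywhere. Take a point with both properties. For $(u',v',w')$ nearby, two applications of \eqref{squeeze} compare $h(u',v',w')$ with $h(2v'-w',v',w')$, a value on $\Pi$. This proves differentiability.
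\end{proof}

We record two consequences of (P3). If $\la_i-\la_{i+1}=\tau$ is the larger gap, then
\begin{equation}\label{one}
h_{i+1}>0\ \Rightarrow\ h_i\ge g(\tau),\qquad h_i<1\ \Rightarrow\ h_{i+1}\le1-g(\tau).
\end{equation}
On $\Pi$ we can use (P3) for both values of $i$, and we get
\begin{equation}\label{two}
h_3>0\ \Rightarrow\ h_1,h_2\ge g(\tau),\qquad h_1<1\ \Rightarrow\ h_2,h_3\le1-g(\tau).
\end{equation}
These implications are trivially true when $g(\tau)=0$.

Fix $0\le y_0<L\le1$, and define on $[y_0,L]$
\[
p(u)=\frac{d}{du}h(u,y_0,y_0)\in[0,1],\qquad r(y)=\frac d{dy}h(L,y,y)\in[0,2].
\]
By (P2), whenever both sides exist,
\begin{equation}\label{dom}
h_1(u,v,w)\le p(u)\qquad(v,w\ge y_0).
\end{equation}
Let $U,W\subset[y_0,L]$ be the supports of the measures $(1-p(u))\,du$ and $r(y)\,dy$, respectively. In the rest of this section, either $k=2$, or $k=1$ and $t>3/4$.

\begin{proposition}\label{ends}
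If $y_0\in W$ and $L\in U$, then $\int_{y_0}^L(kp-r)\ge kt(L-y_0)$.
\end{proposition}

\begin{proof}[Proof that Proposition \ref{ends} implies Theorem \ref{profile}(i) and (ii)]
Suppose that
\[
h(1,0,0)<s<\min\Big\{1,\alpha,\frac{\alpha+kt}{k+1}\Big\}.
\]
On the triangle $0\le y\le x\le1$, consider $h(x,y,y)-sx-(\alpha-s)y$. It is nonnegative when $x=y$ and negative at $(1,0)$. So it attains its minimum at a point $(L,y_0)$ with $L>y_0$. Minimality gives
\[
\int_{y_0}^yr\ge(\alpha-s)(y-y_0),\qquad\int_x^Lp\le s(L-x)\qquad(x,y\in[y_0,L]).
\]
Hence $y_0\in W$ and $L\in U$. Proposition \ref{ends} yields $ks-(\alpha-s)\ge kt$, a contradiction.
\end{proof}

The proof of Proposition \ref{ends} needs three lemmas. The first is a pointwise estimate. Define the nondecreasing function
\[
\varphi(a)=(a-t)_++(a-2t)_+\quad(0\le a<1),\qquad\varphi(1)=2.
\]

\begin{lemma}\label{pointwise}
We have $r\le\varphi(p)$ almost everywhere on $[y_0,L]$.
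\end{lemma}

\begin{proof}
Since $G(z)\ge tz$, the set $\{g\ge t\}$ has positive measure in every interval $(0,\e)$. By Lemma \ref{wall}, there are arbitrarily small $\tau>0$ such that $g(\tau)\ge t$ and $h$ is differentiable at $(v+\tau,v,v-\tau)$ for almost every $v$. At these points, (P3) gives $h_2+h_3\le\varphi(h_1)$. By (P2) and \eqref{dom},
\[
\frac d{dv}h(L,v,v-\tau)\le\varphi(p(v+\tau))\quad\text{for a.e. }v\in(y_0+\tau,L-\tau).
\]
Integrate over $[y+\tau,x-\tau]$ and let $\tau\to0$. This gives $\int_y^xr\le\int_y^x\varphi(p)$ for all $y<x$ in $[y_0,L]$.
\end{proof}

The second lemma shows that any increase of $h(L,\cdot,\cdot)$ forces $p$ to be large afterwards.

\begin{lemma}\label{forward}
Let $y_0\le w\le v\le L$ and $u_1\le u_2\le L$.
\begin{itemize}
\item[(a)] Suppose that $h(L,\cdot,w)$ is not constant on any neighbourhood of $v$ in $[w,L]$. If $u_1\ge2v-w$, then
\[
\int_{u_1}^{u_2}p\ge G(u_2-v)-G(u_1-v).
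\]
\item[(b)] Suppose that $0<\e\le L-w$ and $h(L,v,w+\e)>h(L,v,w)$. If $w\le u_1\le2v-w$, then
\[
\int_{u_1}^{u_2}p\ge t(u_2-w)-2G\big(\tfrac{u_1-w}2\big)-O(\e).
\]
\item[(c)] If $y\in W$ and $y\le z\le L$, then $\int_y^zp\ge t(z-y)$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) There are $v'<v''$ in $(w,L]$, arbitrarily close to $v$, with $h(L,v'',w)>h(L,v',w)$. This inequality persists if $w$ is increased slightly. By Rademacher's and Fubini's theorems, we can choose $\tilde w\in(w,v')$ and $\tilde v\in(v',v'')$ such that $\partial_vh(L,\tilde v,\tilde w)>0$ and $h$ is differentiable at $(u,\tilde v,\tilde w)$ for almost every $u$.

For $u\in(2\tilde v-w,L)$, the larger gap at $(u,\tilde v,\tilde w)$ is $u-\tilde v$, and $h_2>0$ there by (P2). So \eqref{one} and \eqref{dom} give $p(u)\ge g(u-\tilde v)$ for almost every such $u$. Integrate and let $\tilde v\to v$.

(b) The function $D(z)=h(L,z,w+\e)-h(L,z,w)$ is continuous, nonnegative and nonincreasing, and $D(v)>0$. Put
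\[
v^*=\sup\{z\le L:D(z)>0\},\qquad u^*=2v^*-w\ge u_1.
\]
Choose $z\in[v,v^*]$ with $z>v^*-\e$ and $D(z)>0$. By Lemma \ref{wall}, there is $\tilde w\in(w,w+\e)$ such that $\partial_wh(L,z,\tilde w)>0$ and $h$ is differentiable at $(u,\frac{u+\tilde w}2,\tilde w)$ for almost every $u$.

For $\tilde w<u<\min\{L,2z-\tilde w\}$, we have $h_3>0$ at this point by (P2). So \eqref{two} and \eqref{dom} give $p(u)\ge g(\frac{u-\tilde w}2)$ for almost every such $u$. With $\bar u=\min\{u_2,u^*\}$, we obtain
\begin{equation}\label{first}
\int_{u_1}^{\bar u}p\ge2G\big(\tfrac{\bar u-w}2\big)-2G\big(\tfrac{u_1-w}2\big)-O(\e).
\end{equation}
If $u_2\le u^*$, this proves (b).

Otherwise $v^*<L$, so $D(v^*)=0$ and $v^*>v$. For all $z\in[v,v^*)$ we then have
\[
h(L,v^*,w)-h(L,z,w)\ge D(z)-D(v^*)>0.
\]
Part (a) gives $\int_{u^*}^{u_2}p\ge G(u_2-v^*)-G(v^*-w)$. Add this to \eqref{first}, and use $G(v^*-w)+G(u_2-v^*)\ge t(u_2-w)$.

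(c) For small $\e>0$ there is an interval $[w,w+\e]\subset[y_0,L]$, with $|w-y|\le\e$, such that $h(L,w+\e,w+\e)>h(L,w,w)$. If $h(L,w+\e,w)>h(L,w,w)$, then (a) applies to some $v\in[w,w+\e]$. If not, then (b) applies with $v=w+\e$ and $u_1=w$. Either way, $\int_y^zp\ge t(z-y)-O(\e)$.
\end{proof}

The third lemma is the block estimate.

\begin{lemma}\label{block}
Let $y\in W$, $x\in U$ and $y\le x\le z\le L$. Put $\Lambda=x-y+\int_x^zp$. Then
\[
k\Lambda-\int_y^xr\ge kt(z-y).
\]
\end{lemma}

\begin{proof}
By Lemma \ref{forward}(c),
\begin{equation}\label{easy}
\Lambda\ge\int_y^zp\ge t(z-y).
\end{equation}
So we may assume $y<x$. Let $0<\e<(x-y)/3$. Since $x\in U$, the set $\{p<1\}$ has positive measure near $x$. By Rademacher's theorem and Lemma \ref{wall}, we can choose $x'<L$ within $\e$ of $x$ such that:
\begin{itemize}
\item $p(x')$ exists and is less than $1$;
\item $h$ is differentiable at $(x',v,w)$ for a.e.\ $(v,w)$;
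\item for a.e.\ $v$, $h$ is differentiable at $(x',v,2v-x')$, and $h(L,\cdot,\cdot)$ is differentiable at $(v,2v-x')$.
\end{itemize}
Next choose $y'\in(y,y+\e)$ such that $h$ is differentiable at $(x',v,y')$ for almost every $v$. Put $z'=\max\{z,x'\}$.

Join $(y',y')$ to $(x',x')$ by the path $v\mapsto(v,w(v))$, where $w(v)=\max\{y',2v-x'\}$. For $v,w\in(y',x')$ define
\[
b(v)=h_2(L,v,w(v)),\qquad c(w)=h_3\big(L,\tfrac{x'+w}2,w\big).
\]
Integrating along the path gives
\begin{equation}\label{split}
\int b+\int c=h(L,x',x')-h(L,y',y')=\int_y^xr+O(\e).
\end{equation}
At the point $(x',v,w(v))$, the larger gap is $x'-v$, and $h_1\le p(x')<1$. By (P2), \eqref{one} and \eqref{two}, almost everywhere
\begin{equation}\label{bc}
b(v)\le1-g(x'-v),\qquad c(w)\le1-g\big(\tfrac{x'-w}2\big).
\end{equation}

\smallskip\noindent\emph{Step 1: $\Lambda-\int b\ge t(z-y)-O(\e)$.}
By \eqref{easy} we may assume $\int b>0$. Let $v_1$ be the essential infimum of $\{b>0\}$. By \eqref{bc},
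\[
\int b\le x'-v_1-G(x'-v_1).
\]
For almost every $v>v_1$, (P2) gives $h_2(L,v,w(v_1))\ge b(v)$. Also $2v_1-w(v_1)\le x'$. So Lemma \ref{forward}(a) applies, and
\[
\int_{x'}^{z'}p\ge G(z'-v_1)-G(x'-v_1).
\]
Subtracting, we get $\Lambda-\int b\ge v_1-y+G(z'-v_1)-O(\e)\ge t(z-y)-O(\e)$.

\smallskip\noindent\emph{Step 2: $\Lambda-\int c\ge t(z-y)-O(\e)$.}
Again we may assume $\int c>0$. Let $w_1$ be the essential infimum of $\{c>0\}$, and put $v=\frac{x'+w_1}2$. By \eqref{bc},
\[
\int c\le x'-w_1-2G\big(\tfrac{x'-w_1}2\big).
\]
For almost every $w>w_1$, (P2) gives $h_3(L,v,w)\ge c(w)$. So Lemma \ref{forward}(b) applies with $u_1=x'=2v-w_1$ and arbitrarily small increments. It gives
\[
\int_{x'}^{z'}p\ge t(z'-w_1)-2G\big(\tfrac{x'-w_1}2\big).
\]
Subtracting, we get $\Lambda-\int c\ge w_1-y+t(z'-w_1)-O(\e)\ge t(z-y)-O(\e)$.

\smallskip\noindent\emph{Step 3: if $t>3/4$, then $\int c=0$.}
Suppose not. Choose $w$ with $c(w)>0$ such that $h$ is differentiable at $(w+2\tau,w+\tau,w)$ for almost every $\tau$, and at $(x',v,w)$ for almost every $v$. Put $T=\frac{x'-w}2$. We estimate $h(x',w+T,w)-h(w,w,w)$ in two ways.

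For $0<\tau<T$, we have $h_3\ge c(w)>0$ at $(w+2\tau,w+\tau,w)$. So $2h_1+h_2\ge3g(\tau)$ there, by \eqref{two}. Hence the difference is at least $3G(T)$.

On the other hand, $h(x',w,w)-h(w,w,w)\le2T$. For $w<v<w+T$, \eqref{one} gives $h_2(x',v,w)\le1-g(x'-v)$. Hence the difference is at most $3T-G(2T)+G(T)$.

It follows that $4tT\le2G(T)+G(2T)\le3T$, a contradiction.

\smallskip
For $k=2$, add Steps 1 and 2. For $k=1$, combine Steps 1 and 3. In both cases \eqref{split} gives the lemma as $\e\to0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{ends}]
Let $Y(z)=\int_{y_0}^z(kp-r-kt)$. We claim that
\begin{equation}\label{ae}
Y'\ge0\quad\text{a.e.\ on }W\cap U.
\end{equation}
Almost every $z\in W\cap U$ is a Lebesgue point of $p$ and $r$, and a limit of points of $W$ from the left. At such a point, Lemma \ref{forward}(c) gives $p(z)\ge t$, and Lemma \ref{block} with $x=z$ gives $r(z)\le k(1-t)$. The latter settles the case $p(z)=1$. If $p(z)<1$, then $r(z)\le\varphi(p(z))\le k(p(z)-t)$ by Lemma \ref{pointwise}. Here we used that $2t>1$ when $k=1$. This proves \eqref{ae}.

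Suppose that $Y(L)<0$, and let $Y(L)<\eta<0$. Define
\[
y=\max\{y'\in W:Y(y')\ge\eta\},\qquad x=\min(U\cap[y,L]).
\]
These exist because $y_0\in W$ and $L\in U$. Let $z=\inf(W\cap(x,L])$, or $z=L$ if this set is empty. Almost everywhere, $p=1$ on $[y,x]$ and $r=0$ on $[x,z]$. So Lemma \ref{block} says that $Y(z)\ge Y(y)\ge\eta$.

Thus $z\ne L$, and so $z\in W$. By the maximality of $y$, we have $y=x=z$. Hence $y\in W\cap U$, and $y$ is a limit from the right of points of $W$. At those points $Y<\eta$. Therefore $Y(y)=\eta$, and $Y'(y)\le0$ if this derivative exists.

We have shown that the interval $(Y(L),0)$ lies in $Y(Z)$, where $Z$ is the set of points of $W\cap U$ at which $Y'$ is nonpositive or undefined. By \eqref{ae}, $Y'=0$ almost everywhere on $Z$. Since $Y$ is Lipschitz, $Y(Z)$ has measure zero. This is a contradiction.
\end{proof}

\section{Proof of Theorem \ref{regular}}

\subsection{Proof of Theorem \ref{profile}(iii)}
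As before, it suffices to bound $h(1,0,0)$. For $n\ge0$, define $p_n,r_n$ on $[0,1]$ as follows. On each dyadic interval $[y_0,L]$ of length $2^{-n}$, they are the functions $p,r$ attached to that interval. Then
\[
\int_{y_0}^L(p_n+r_n)=h(L,L,L)-h(y_0,y_0,y_0)=\alpha(L-y_0).
\]
By (P2), almost everywhere $p_n$ decreases to a limit $p_\infty$ and $r_n$ increases to a limit $r_\infty$. The function $p_\infty+r_\infty$ has average $\alpha$ on every dyadic interval, so it equals $\alpha$ almost everywhere.

Lemma \ref{pointwise} gives $r_n\le\varphi(p_n)$, and $\varphi$ is continuous on $[0,1)$. So at almost every point where $p_\infty<1$,
\[
\alpha\le p_\infty+\varphi(p_\infty)=\max\{p_\infty,\ 2p_\infty-t,\ 3p_\infty-3t\}.
\]
Therefore
\[
h(1,0,0)=\int_0^1p_0\ge\int_0^1p_\infty\ge\min\big\{1,\alpha,\tfrac{\alpha+t}2,\tfrac\alpha3+t\big\}.
\]
This completes the proofs of Theorems \ref{planes}--\ref{profile}.\qed

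\subsection{Proof of Proposition \ref{examples}}
Let $t>0$ be smaller than the bound in question. We construct compact sets $A$ and $\Theta$ such that $A$ has Hausdorff and packing dimension $\alpha$, $\dim\Theta\ge t$, and every $\theta\in\Theta$ is exceptional.

First we choose $d_1,d_2,d_3\in[0,1]$ with sum $\alpha$. For planes, put
\[
s'=\min\big\{\tfrac{2\alpha}3+t,\tfrac{\alpha+1+t}2\big\}<s,\quad d_3=\alpha-s',\quad d_2=d_3+t,\quad d_1=\min\{1,d_2+t\}.
\]
Then $d_1+d_2=s'$. For lines, put
\[
d_1=\min\big\{\tfrac\alpha3+t,\tfrac{\alpha+t}2\big\}<s,\quad d_2=d_1-t,\quad d_3=(d_2-t)_+.
\]

Set $n_1=1$. For $k\ge2$, put $N_k=kn_{k-1}$, $m_k=kN_k$ and $n_k=k^2N_k$, and let
\[
S_k(d)=\{jN_k+i:\ j\ge0,\ 1\le i\le\lfloor dN_k\rfloor\}.
\]
Let $S(d)\subset\mathbb N$ agree with $\{i:\lfloor di\rfloor>\lfloor d(i-1)\rfloor\}$ on each $(n_{k-1},m_k]$, and with $S_k(d)$ on each $(m_k,n_k]$. It has density $d$. Let $T\subset\mathbb N$ agree with $S_k(t)$ on each $(n_{k-1},n_k]$. It has lower density $t$, and $T\cap[1,n_k]\subset S_k(t)$ for large $k$.

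Let $K(d)$ and $\Theta$ consist of the numbers in $[0,1]$ having a binary expansion supported in $S(d)$ and $T$, respectively. The mass distribution principle gives $\dim\Theta\ge t$. It also shows that the product of $K(d_1),K(d_2),K(d_3)$, in any order, has Hausdorff and box dimension $\alpha$.

Fix a large $k$. Say that a number has \emph{type $d$} if it lies within $k^{O(1)}2^{-n_k}$ of a sum
\[
\sum_{0\le j<k^2}z_j2^{-jN_k},\qquad z_j\in2^{-\lfloor dN_k\rfloor}\mathbb Z,\quad|z_j|\le k^{O(1)}.
\]
The numbers of type $d$ are covered by $2^{(d+o(1))n_k}$ intervals of length $2^{-n_k}$. Sums and differences preserve the type. A product of numbers of types $d$ and $t$ has type $d+t$. Every $\theta\in\Theta$ has type $t$. Every $x\in K(d)$ is the sum of its first $m_k$ binary digits and a number of type $d$, and there are only $2^{o(n_k)}$ choices for those digits.

For planes, take $A=K(d_3)\times K(d_2)\times K(d_1)$. The map $\pi_\theta$ has the same kernel as
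\[
x\mapsto(x_2-\theta x_1,\ x_3-\theta x_2).
\]
Let $\theta\in\Theta$. Once the initial digits of $x$ are fixed, the first coordinate has type $d_2$ up to a translation. The second has type $d_1$ up to a translation, unless $d_1=1$, in which case the trivial covering suffices. Letting $k\to\infty$ gives $\dim\pi_\theta(A)\le d_1+d_2<s$.

For lines, take $A=K(d_1)\times K(d_2)\times K(d_3)$, and note that $K(0)=\{0\}$. The same argument applied to $x_1+\theta(x_2+\theta x_3)$ gives $\dim\rho_\theta(A)\le d_1<s$.\qed

\appendix
\section{Construction of the profile}\label{app}

A set $X$ is a \emph{$(\Delta,\beta,K)$-set} if $|X\cap B(x,r)|_\Delta\le Kr^\beta|X|_\Delta$ for all $x$ and all $r\in[\Delta,1]$. We use the discretized Furstenberg estimate in the following form. It is \cite[Theorem 4.1]{RW}, with lines written in slope--intercept coordinates; see also the discretized theorem in \cite{OPY}.

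\begin{theorem}[Ren--Wang]\label{RWthm}
Let $\beta\in(0,2]$, $g\in(0,1]$, $\eta>0$ and $C\ge1$. There is $\e>0$ such that the following holds for all small $\Delta$. Let $P\subset[0,1]^2$ be a nonempty $(\Delta,\beta,\Delta^{-\e})$-set. For each $y\in P$, let $\Theta(y)\subset[-C,C]$ be a $(\Delta,g,\Delta^{-\e})$-set with $|\Theta(y)|_\Delta\ge M$. Then
\[
\big|\{(m,y_1+my_2):y\in P,\ m\in\Theta(y)\}\big|_\Delta\ge M\Delta^{\eta-\min\{1,\beta,(\beta+g)/2\}}.
\]
\end{theorem}

We also need an elementary fact. Let $\mu$ be a probability measure, and suppose that each cell of $\cP$ meets at most $K$ cells of $\cQ$ within $\operatorname{supp}\mu$. Summing over the cells of the common refinement gives $\int\mu(\cP(x))/\mu(\cQ(x))\,d\mu\le K$. By Markov's inequality,
\begin{equation}\label{markov}
\mu\{x:\mu(\cQ(x))<\kappa K^{-1}\mu(\cP(x))\}\le\kappa.
\end{equation}

\begin{proof}[Proof of Proposition \ref{limit}]
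We drop the index $n$. The symbols $\lessapprox$, $\gtrapprox$ and $\approx$ hide factors $\de^{o(1)}$.

\smallskip\noindent\emph{Step 1: (P1), (P2) and \eqref{unif}.}
Put
\[
h_{x,\theta}(\la)=-N^{-1}\log_2\mu(\cP_{\la,\theta}(x)),\qquad G_\theta(\tau)=-N^{-1}\log_2\nu(I_\tau(\theta)).
\]
These functions are nondecreasing. For fixed $\theta$, the partition $\cP_{\la\vee\la',\theta}$ is the common refinement of $\cP_{\la,\theta}$ and $\cP_{\la',\theta}$, and both of these refine $\cP_{\la\wedge\la',\theta}$. Summing over cells gives
\[
\int\frac{\mu(\cP_{\la,\theta}(x))\,\mu(\cP_{\la',\theta}(x))}{\mu(\cP_{\la\vee\la',\theta}(x))\,\mu(\cP_{\la\wedge\la',\theta}(x))}\,d\mu(x)\le1.
\]
Apply Markov's inequality to this integral at height $N^{10}$. Apply \eqref{markov}, with $\kappa=N^{-10}$, to all nested pairs of our partitions, including the trivial partition, and do the same for $\nu$. There are only $O(N^6)$ pairs. So outside a set of $(x,\theta)$ of measure $O(N^{-4})$, the pair $(h_{x,\theta},G_\theta)$ satisfies (P1), (P2) and $h_{x,\theta}(0)=0$, all up to errors $O(N^{-1}\log N)$.

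By the Arzel\`a--Ascoli theorem, these pairs lie within $o(1)$ of the compact set of pairs that satisfy the same conditions exactly. Cover that set by finitely many small balls, with radii tending to zero slowly in $n$. Pigeonholing and passing to a subsequence gives $\Omega'$ and $(h,G)$ satisfying (P1), (P2) and \eqref{unif}.

\smallskip\noindent\emph{Step 2: a planar configuration.}
Let $\bar\la$, $\bar\tau$ and $i$ be as in (P3). Write
\[
a=h_i(\bar\la),\qquad\beta=h_i(\bar\la)+h_{i+1}(\bar\la),\qquad g=G'(\bar\tau)>0.
\]
Property (P3) is equivalent to $a\ge\min\{1,\beta,(\beta+g)/2\}$, and we may assume $\beta>0$. Fix $\eta>0$, and let $\e$ be given by Theorem \ref{RWthm}.

Let $e_1,e_2,e_3$ be the standard basis of $\R^3$. For small $\ell>0$ and $0\le z\le\ell$, put
\[
\la=\bar\la+\ell e_i,\quad\la^z=\la+z(e_i+e_{i+1}),\quad\la^*=\la+\ell e_i,\quad\tau=\bar\tau+\ell,\quad\Delta=\de^\ell.
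\]
Then $\la_i-\la_{i+1}=\tau$. One checks for $i=1$ and $i=2$ that
\begin{equation}\label{adm}
|\la^z_j-\la^z_{j'}|\le|j-j'|\tau\ \ \text{for all }j,j',\qquad\la_j+|i-j|\tau\ge\la_i+\ell\ \ \text{for }j\ne i,i+1.
\end{equation}
By differentiability, if $\ell$ is small enough then
\begin{equation}\label{frost}
h(\la^z)-h(\la)\ge\beta z-\tfrac{\e\ell}2,\qquad G(\tau+z)-G(\tau)\ge gz-\tfrac{\e\ell}2,
\end{equation}
and $h(\la^*)-h(\la)\le(a+\eta)\ell$. Fix such an $\ell$.

By averaging, there is a dyadic interval $I$ of length $2^{-\lfloor N\tau\rfloor}$ such that $\Omega'\cap(\R^3\times I)$ has positive measure $\gtrapprox\nu(I)$. Let $\theta_0$ be its left endpoint, and put $\cR_z=\cP_{\la^z,\theta_0}$. Admissibility of the frame gives
\begin{equation}\label{frame}
|f_j(\theta)\cdot f_{j'}(\theta_0)|\lesssim\de^{|j-j'|\tau}\qquad(\theta\in I).
\end{equation}
By \eqref{adm} and \eqref{frame}, each cell of $\cR_z$ meets $O(1)$ cells of $\cP_{\la^z,\theta}$, and conversely. In particular, each cell of $\cP_{\la^*,\theta}$ meets $O(1)$ cells of $\cR_0$.

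For each $\theta\in I$, apply \eqref{markov} to these $O(N)$ pairs of partitions, and to $\cP_{\la^*,\theta}$ and its common refinement with $\cR_0$. Take $\kappa=\de^{o(1)}$ so small that at most half of $\Omega'\cap(\R^3\times I)$ is lost. Then average over the cells of $\cR_0$. We obtain $R\in\cR_0$ and $\Omega''\subset\Omega'\cap(R\times I)$, of measure $\gtrapprox\mu(R)\nu(I)$, such that for $(x,\theta)\in\Omega''$ and $0\le z\le\ell$,
\begin{equation}\label{masses}
\mu(\cR_z(x))\approx\de^{h(\la^z)},\quad\nu(I_{\tau+z}(\theta))\approx\de^{G(\tau+z)},\quad\mu(R\cap\cP_{\la^*,\theta}(x))\gtrapprox\de^{h(\la^*)}.
\end{equation}

Let $y(x)\in[0,1]^2$ be obtained by rescaling the coordinates $x\cdot f_i(\theta_0)$ and $x\cdot f_{i+1}(\theta_0)$ on $R$. The cells of $\cR_z$ in $R$ correspond to rectangles with both sides $\sim\de^z$. Put
\[
m(\theta)=2^{\lfloor N\la_i\rfloor-\lfloor N\la_{i+1}\rfloor}\,\frac{f_i(\theta)\cdot f_{i+1}(\theta_0)}{f_i(\theta)\cdot f_i(\theta_0)}.
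\]
Since $f_i'\cdot f_{i+1}$ never vanishes, $|m'|\sim\de^{-\tau}$ and $|m|\lesssim1$ on $I$.

Expand $f_i(\theta)$ in the frame at $\theta_0$. By \eqref{frame} and the second part of \eqref{adm}, the term with index $j\ne i,i+1$ changes $x\cdot f_i(\theta)$ by $O(\de^{\la_i+\ell})$ on $R$. Consequently,
\begin{equation}\label{strip}
y_1+m(\theta)y_2\ \text{ varies by $O(\Delta)$ on }R\cap\cP_{\la^*,\theta}(x).
\end{equation}

\smallskip\noindent\emph{Step 3: counting.}
Call a cell $Q\in\cR_\ell$ and a dyadic interval $J$ of length $2^{-\lfloor N(\tau+\ell)\rfloor}$ \emph{partners} if $Q\times J$ meets $\Omega''$. Put
\[
K=\de^{h(\la)-h(\la^\ell)},\qquad M=\de^{G(\tau)-G(\tau+\ell)}.
\]
By \eqref{masses}, $\lessapprox K$ cells and $\lessapprox M$ intervals have a partner, and there are $\gtrapprox KM$ pairs of partners. So there are $\approx K$ cells which have $\approx M$ partners each. Let $P$ consist of one point $y(Q)$ from each of these cells. Let $\Theta(y(Q))$ consist of the slopes $m_J$ of the partners of $Q$, where $m_J$ is the value of $m$ at the left endpoint of $J$.

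By \eqref{masses}, a cell of $\cR_z$ contains $\lessapprox K\de^{h(\la^z)-h(\la)}$ of the chosen cells. Likewise, a dyadic interval of length $2^{-\lfloor N(\tau+z)\rfloor}$ contains $\lessapprox M\de^{G(\tau+z)-G(\tau)}$ intervals that have a partner. So by \eqref{frost}, for large $n$, $P$ is a $(\Delta,\beta,\Delta^{-\e})$-set and each $\Theta(y)$ is a $(\Delta,g,\Delta^{-\e})$-set.

Now fix $J$, and let $Q$ be a partner of $J$. By \eqref{masses} and \eqref{strip}, there is a subset of $R$ of measure $\gtrapprox\de^{h(\la^*)}$ on which $y_1+m_Jy_2$ is within $O(\Delta)$ of its value at $y(Q)$. Since $\mu(R)\approx\de^{h(\la)}$, these values have $\Delta$-covering number $\lessapprox\de^{h(\la)-h(\la^*)}\le\Delta^{-a-\eta}$ as $Q$ varies. Summing over $J$ and applying Theorem \ref{RWthm}, we get
\[
M\Delta^{-a-\eta}\gtrapprox M\Delta^{\eta-\min\{1,\beta,(\beta+g)/2\}}.
\]
Letting $n\to\infty$ and then $\eta\to0$ proves (P3).
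\end{proof}

\end{document}
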